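\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand{\T}{\mathcal{T}(\Sigma)}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\dte}{d_{\mathrm{Te}}}
\newcommand{\sys}{\operatorname{sys}}

\begin{document}

\title{Geodesic rays of Thurston's metric and associahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the asymptotic behaviour of all geodesic rays of Thurston's metric which end at a minimal filling lamination, uniquely ergodic or not. Each of them approaches, at a doubly exponential rate, an explicit model ray determined by a path in a product of associahedra, with one factor for each complementary polygon of the lamination. We determine which paths occur, and when the Teichm\"uller distance between two rays tends to zero. Stretch rays correspond to the vertices of the product. As an application, we find the union of all the axes of a pseudo-Anosov map which fixes its separatrices.
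\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus at least two, with fundamental group $\Gamma$ and Teichm\"uller space $\T$. Thurston's asymmetric distance on $\T$ is
$$
d(g,h)=\log\sup_{\gamma}\frac{\ell_h(\gamma)}{\ell_g(\gamma)},
$$
where $\gamma$ runs over the simple closed curves. We write $\dte$ for the Teichm\"uller distance.

A \textbf{ray} is a path $t\mapsto h_t$, $t\geq0$, with $d(h_s,h_t)=t-s$ for $s\le t$. Thurston's stretch rays are the best known examples. They are very special ones, since geodesics for $d$ are far from unique. Along any ray, the functions $e^{-t}\ell_{h_t}$ decrease to $i(\lambda,\cdot)$ for a non-zero measured lamination $\lambda$ (see \cite{walsh}). We call $\lambda$ the \textbf{endpoint} of the ray. Translating the parameter multiplies $\lambda$ by a constant.

Two rays $g_t,h_t$ are \textbf{asymptotic} if $d(g_t,h_t)$ and $d(h_t,g_t)$ tend to zero, and \textbf{strongly asymptotic} if $\dte(g_t,h_t)$ tends to zero. The second property implies the first, by Wolpert's inequality $d\le2\dte$. The first implies that the endpoints are equal.

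We shall classify the rays whose endpoint $\lambda$ is \textbf{filling}. By this we mean that $\lambda$ is minimal and that its complementary regions are ideal polygons $R_1,\dots,R_n$, with $p_1,\dots,p_n$ sides. No assumption is made on the transverse measure.

A \textbf{necklace} is an ideal polygon with a horoball at each vertex, such that consecutive horoballs are tangent. For a diagonal $a=\{i,j\}$, let $y_a=y_{ij}$ be the signed distance between the horoballs $i$ and $j$. We consider tuples $P=(P^1,\dots,P^n)$ of necklaces, up to isometry, where the \emph{vertices} of $P^k$ are labelled by the \emph{sides} of $R_k$. A diagonal is thus a pair of non-adjacent sides of some $R_k$. A geodesic \textbf{follows} this diagonal when it crosses $R_k$ from one of these sides to the other. Set
$$
\A(\lambda)=\{P\ :\ y_a(P)\geq0\ \text{for every diagonal }a\}.
$$
The numbers $e^{y_a/2}$ are the entries of a frieze pattern, and $\A(\lambda)$ is a superunitary region in the sense of Gunawan and Muller. By their main theorem \cite{gm}, it is homeomorphic to a product of associahedra, of dimensions $p_k-3$. Its \textbf{vertices} are the points $P^\Delta$ at which $y_a=0$ for all the diagonals of a triangulation $\Delta$ of the $n$ polygons.

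A continuous path $t\mapsto P_t$ in $\A(\lambda)$ is \textbf{admissible} if $e^{-t}y_a(P_t)$ is non-increasing for every diagonal $a$. Constant paths are admissible. So is any path which moves slowly enough in a compact subset of the interior.

When $\lambda$ is orientable, one parameter is redundant. In that case, fix a co-orientation of $\lambda$, and let $\epsilon_i=\pm1$ record whether it points out of the polygon along the side $i$. \textbf{Sliding} $P$ by $c\in\R$ means replacing each $y_{ij}$ by $y_{ij}+c(\epsilon_i+\epsilon_j)$. Put $|P-P'|=\max_a|y_a(P)-y_a(P')|$. Let $\|P-P'\|$ be the infimum of this quantity over all slidings of $P$ if $\lambda$ is orientable, and let $\|P-P'\|=|P-P'|$ otherwise.

Here is our main result.

\begin{theoA}
Let $\lambda$ be a filling measured lamination. There is a continuous map $(t,P)\mapsto m_t(P)$ from $\R\times\A(\lambda)$ to $\T$ with the following properties.
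\begin{enumerate}
\item For every admissible path, $t\mapsto m_t(P_t)$ is a ray with endpoint $\lambda$.
\item For every ray $h_t$ with endpoint $\lambda$, there are an admissible path $P_t$ and $\delta>0$ such that
$$
\dte\big(h_t,m_t(P_t)\big)=O(e^{-\delta e^t}).
$$
If a closed geodesic $\gamma$ follows each diagonal $a$ exactly $n_a(\gamma)$ times, then, for some $\delta_\gamma>0$,
$$
\ell_{h_t}(\gamma)=e^t\,i(\lambda,\gamma)+\sum_an_a(\gamma)\,y_a(P_t)+O(e^{-\delta_\gamma e^t}).
$$
\item Two rays with endpoint $\lambda$, and with paths $P_t$, $P'_t$ as in \textup{(2)}, are strongly asymptotic if and only if $\|P_t-P'_t\|\to0$.
\item Two asymptotic rays with endpoint $\lambda$ are strongly asymptotic in each of the following cases: all the $p_k$ are odd; the systole is bounded below along the rays; both paths converge.
\end{enumerate}
\end{theoA}

The strong asymptotic classes of rays ending at $\lambda$ are therefore in bijection with the asymptotic classes of admissible paths. This set depends only on the numbers $p_k$ and on whether $\lambda$ is orientable. Stretch rays account for finitely many classes.

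\begin{theoB}
Let $\lambda$ be filling. Given a stretch ray with endpoint $\lambda$, the diagonals followed by the leaves of its support form a triangulation $\Delta$, and the ray is strongly asymptotic to $m_t(P^\Delta)$. Every triangulation occurs. Two such rays are asymptotic if and only if $\|P^\Delta-P^{\Delta'}\|=0$. In particular, if $\lambda$ is not orientable, the number of asymptotic classes of stretch rays with endpoint $\lambda$ is the product of Catalan numbers
$$
\prod_{k=1}^n\frac1{p_k-1}\binom{2p_k-4}{p_k-2}.
$$
All the rays with endpoint $\lambda$ are asymptotic to one another if and only if every $R_k$ is a triangle.
\end{theoB}

The supports of stretch rays are not required to be chain recurrent here. For periodic geodesics, the approximation in Theorem A becomes exact.

\begin{theoC}
Let $\varphi$ be a pseudo-Anosov map which fixes each of its separatrices, with $\varphi\lambda=K\lambda$ and $K>1$. The set where $d(h,\varphi h)$ takes its minimal value $\log K$ is $\{m_t(P):t\in\R,\ P\in\A(\lambda)\}$, for a suitable choice of the map $m$. If $\lambda$ is not orientable, this set is homeomorphic to $\R\times\A(\lambda)$.
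\end{theoC}

These results should be compared with Masur's theorem \cite{masur} that two Teichm\"uller rays with the same filling, uniquely ergodic vertical foliation are asymptotic. For Thurston's metric, unique ergodicity is neither necessary nor sufficient. What matters is the complement of the lamination.

Papadopoulos \cite{pap} proved that a stretch ray converges to its horocyclic lamination, and Walsh \cite{walsh} that every ray converges in Thurston's compactification. Th\'eret \cite{theret} studied when two stretch rays ending at multicurves stay a bounded distance apart, and found doubly exponential rates along them. His computation in a cylinder reappears in Section \ref{s:problem}. The union of the geodesics with given endpoints was described by Dumas, Lenzhen, Rafi and Tao \cite{dlrt} for the punctured torus. Pan and Wolf \cite{pw} described it for closed surfaces, allowing an endpoint at infinity and using Lipschitz maps to trees. Stretch lines associated with pseudo-Anosov maps are studied in \cite{lpst}. The idea of building geodesics from Lipschitz maps between complementary regions is Thurston's \cite{thu}. It has been applied to regions other than triangles by several authors; see for instance \cite{cf,ct,pw}.

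The main point of the present paper is that an \emph{arbitrary} ray is forced to approach one of a family of explicit models. This comes from the Ptolemy relation (Section \ref{s:lengths}) and from the convexity of lengths in shear coordinates (Section \ref{s:conv}). We do not treat non-filling endpoints, and we do not claim that asymptotic rays are strongly asymptotic outside the cases listed in Theorem A(4).

\section{Preliminaries}

From now on, $\lambda$ is a fixed filling measured lamination and $\A=\A(\lambda)$. We write $a(t)\approx b(t)$ when $a(t)-b(t)=O(e^{-\delta e^t})$ as $t\to\infty$, for some $\delta>0$. The constants may depend on everything except $t$.

\subsection{Stretch maps and shears}
For four distinct points of the circle at infinity of $h\in\T$, we use the logarithmic cross-ratio
$$
[\xi,\xi';\eta,\eta']_h=\log\frac{|\xi-\eta|\,|\xi'-\eta'|}{|\xi-\eta'|\,|\xi'-\eta|}.
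$$
We shall use the following results. The first two are due to Thurston \cite{thu} (see also \cite{bon}), and the third to Bestvina, Bromberg, Fujiwara and Souto \cite{bbfs}.

\begin{enumerate}
\item[(T1)] The number $e^{d(g,h)}$ is the least Lipschitz constant of a map from $g$ to $h$ homotopic to the identity, and it is attained. It is also the ratio of the lengths of some measured lamination. Every map with the least constant sends the leaves of such a lamination onto the corresponding geodesics, multiplying arc length by $e^{d(g,h)}$.
\item[(T2)] Let $\mu$ be a complete lamination, that is, one whose complementary regions are ideal triangles. For any measured foliation $G$ transverse to $\mu$, there is a hyperbolic metric for which $\mu$ is geodesic and $G$ is the horocyclic foliation. Replacing $G$ by $e^tG$ gives the stretch ray with support $\mu$. The stretch maps are $e^t$-Lipschitz and multiply arc length on $\mu$ by $e^t$.
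\item[(S)] Suppose that $\mu$ has finitely many leaves. The shears along these leaves define a homeomorphism $\sigma$ from $\T$ onto an open convex cone. The lengths of the closed leaves are linear in $\sigma$, and the cone is defined by their positivity. The length of every closed curve is a convex function of $\sigma$.
\end{enumerate}

In (S), stretching along $\mu$ is scalar multiplication. Each shear is the signed distance between two horocycles determined by ideal triangles. In the upper half-plane, the horocycle determined by the triangle $\xi\eta\zeta$ at $\xi$ has diameter $|\xi-\eta||\xi-\zeta|/|\eta-\zeta|$. Hence each coordinate of $\sigma$ is a fixed linear combination of logarithmic cross-ratios of fixed points of elements of $\Gamma$.

\subsection{The dual tree}
Let $T$ be the $\R$-tree dual to $\lambda$, and let $\pi:\widetilde\Sigma\to T$ be the projection. The translation length of $\gamma$ on $T$ is $i(\lambda,\gamma)$. The branch points of $T$ are the complementary polygons of $\widetilde\lambda$, and the directions at a branch point are the sides of the polygon. The other points are called \textbf{regular}. They are leaves of $\widetilde\lambda$, they have two directions, and they are dense in every segment.

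Let $n_a[p,q]$ be the number of times that a segment $[p,q]$ of $T$ follows the diagonal $a$. It is finite, because a compact geodesic arc crosses all but finitely many polygons through a cusp.

A point at infinity which is not an endpoint of a leaf of $\widetilde\lambda$ has a basis of neighbourhoods cut off by regular leaves. This applies to the fixed points of the non-trivial elements of $\Gamma$.

\subsection{Necklaces}
Consider an ideal polygon with a horoball at each vertex. Following Penner \cite{penner}, put $x_{ij}=e^{y_{ij}/2}$ and $x_{ii}=0$. One has $x_{ij}=|\det(v_i,v_j)|$ for suitable vectors $v_i\in\R^2$. For vertices in cyclic order, the Ptolemy relation reads
$$
x_{ik}x_{jl}=x_{ij}x_{kl}+x_{il}x_{jk}.
$$
The $y_{ij}$ of the sides and of the diagonals of a triangulation are global coordinates, and the other $y_{ij}$ are smooth functions of them. Necklaces are defined by $x_{i,i+1}=1$. We fix a triangulation and use it to identify the space of tuples of necklaces with $\R^D$, where $D=\sum(p_k-3)$.

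\begin{lemma}\label{l:alg}
\begin{enumerate}
\item[(a)] If $x_{ij}\ge1$ for all $i\neq j$ and $x_{i,i+1}\le B$ for all $i$, then all the $x_{ij}$ are bounded in terms of $B$ and the number of vertices. In particular, $\A$ is compact.
\item[(b)] On each compact subset of $\R^D$, one has $|P-P'|\le C\max_a\big(y_a(P')-y_a(P)\big)$.
\item[(c)] On a neighbourhood of $\A$, there are a smooth vector field $V$ and a constant $\kappa>0$ such that $dy_a(V)\le y_a-\kappa$ for every diagonal $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $x_{ij}$ maximal. We may assume that $\{i,j\}$ is a diagonal. Then
$$
x_{ij}\,x_{i-1,i+1}\le B\,(x_{i-1,j}+x_{i+1,j}),
$$
so $x_{i-1,i+1}\le2B$. Delete the vertex $i$. By induction, $x_{i-1,j}$ and $x_{i+1,j}$ are bounded, and the same inequality then bounds $x_{ij}$.

(b) Put $w=y(P')-y(P)$. For each diagonal $\{i,j\}$, we have $x_{ij}x_{i+1,j+1}=1+x_{i+1,j}x_{i,j+1}$. The mean value theorem gives
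$$
w_{ij}+w_{i+1,j+1}=\theta_{ij}\,(w_{i+1,j}+w_{i,j+1}),\qquad 0\le\theta_{ij}\le\theta<1,
$$
where $\theta$ depends only on the compact set. Add these relations. Each diagonal appears twice on the left and at most twice on the right, and $w$ vanishes on the sides. Hence $\sum c_aw_a=0$ with $2-2\theta\le c_a\le2$, which implies (b).

(c) Let $P\in\A$. By the Ptolemy relation, two diagonals with $y_a(P)=0$ cannot cross. These diagonals thus belong to a triangulation, and the corresponding $dy_a$ are independent. So there is a small vector $v$ with $dy_a(v)<y_a(P)$ for all $a$. This condition is open in $P$ and convex in $v$, and we conclude with a partition of unity.
\end{proof}

The \textbf{depth} of a point in a horoball is its distance to the bounding horocycle. Fix a compact neighbourhood $U$ of $\A$ so small that, for $P\in U$, the parts of the horoballs at depth at least $1/2$ are disjoint and meet only the two sides issuing from their own vertex. A \textbf{spike} is the part of a polygon lying at depth at least $1$ in one horoball. What remains of the polygon is its \textbf{core}. A spike is foliated by geodesic rays and by horocyclic arcs. The arc at depth $r$ has length $be^{-r}$, where $b$ is bounded above and away from zero on $U$.

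\begin{lemma}\label{l:maps}
Let $P,P'\in U$.
\begin{enumerate}
\item[(a)] Let $K\geq1$, and suppose that $y_a(P')\le Ky_a(P)$ for all $a$. There are $K$-Lipschitz maps $P^k\to P'^k$ which preserve the tangency points and multiply arc length on the sides by $K$.
\item[(b)] There are bi-Lipschitz homeomorphisms $P^k\to P'^k$ which preserve the tangency points, are isometric on the sides, and preserve the depth and both foliations in the spikes. Their constants are uniformly bounded, and tend to $1$ as $|P-P'|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) View $\HH$ as the space of positive definite symmetric matrices of determinant one. The point of the side $\{i,i+1\}$ at signed distance $r$ from the tangency point is $e^rv_iv_i^{\top}+e^{-r}v_{i+1}v_{i+1}^{\top}$. Let $\rho$ be its distance to the point with parameter $s$ on the side $\{j,j+1\}$. Then $2\cosh\rho$ is the sum of the squares of the entries of
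$$
M=\begin{pmatrix}x_{ij}\,e^{(r+s)/2}&x_{i,j+1}\,e^{(r-s)/2}\\ x_{i+1,j}\,e^{(s-r)/2}&x_{i+1,j+1}\,e^{-(r+s)/2}\end{pmatrix}.
$$
As $\det M=\pm1$, the number $e^{\rho/2}$ is the operator norm $\|M\|$. Let $M'$ be the corresponding matrix for $P'$, $Kr$ and $Ks$. Its entries satisfy
$$
0\le M'_{uv}\le (M_{uv})^K\le\|M\|^{K-1}M_{uv}.
$$
Hence $\|M'\|\le\|M\|^K$, and the boundary map is $K$-Lipschitz. Since $K\geq1$, it has a $K$-Lipschitz extension to $\HH$, by the Kirszbraun--Valentine theorem (see \cite[\S3]{gk}). Compose this extension with the projection onto the convex set $P'^k$.

(b) On a spike with vertex $\infty$ in the upper half-plane, use $(X,Y)\mapsto(b'X/b,Y)$. The cores form a smooth compact family of surfaces with corners. On them, use diffeomorphisms which are affine on the edges, taken from local trivialisations of this family when $P$ and $P'$ are close.
\end{proof}

\section{Model rays}\label{s:model}

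\subsection{Construction of the surfaces}
Represent $\lambda$ by a measured foliation $F$ without saddle connections. It has one singularity for each $R_k$, whose sectors correspond to the sides of $R_k$, and $T$ is the leaf space of $\widetilde F$.

The foliation $F$ is the vertical foliation of a flat structure. Indeed, by recurrence there is a closed curve transverse to $F$, and resolving its double points gives a transverse multicurve. Cut $\Sigma$ along this multicurve, and along the separatrices up to their first intersection with it. Give each of these separatrix segments the length $1/2$. The pieces become Euclidean rectangles, or annuli, of height one. After a shear $(X,Y)\mapsto(X,Y+sX)$, with $s$ outside a countable set, there is no horizontal saddle connection.

Opening the horizontal separatrices now gives a measured lamination $\nu$ transverse to $F$. Its complementary regions are ideal polygons $D_1,\dots,D_n$, and the vertices of $D_k$ correspond to the sides of $R_k$. The region $D_k$ contains one singularity of $F$, whose separatrices reach the sides of $D_k$ at points that we call \textbf{base points}. Every other arc of $F$ in $D_k$ joins two adjacent sides.

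For $t\in\R$ and $P\in U$, we say that a hyperbolic metric on $\Sigma$ has \textbf{type} $(t,P)$ if it satisfies the following three conditions.
\begin{enumerate}
\item[(M1)] The leaves of $\nu$ are geodesics, with arc length $e^t$ times the measure of $F$.
\item[(M2)] The completion of $D_k$ is isometric to $P^k$, respecting the labels, and the base points correspond to the tangency points.
\end{enumerate}
The union $N$ of $\nu$ and the spikes is then foliated by geodesics, and the tangent line field of this foliation is uniformly Lipschitz. A segment of an orthogonal trajectory in $N$ is called a \textbf{horocyclic segment}. As usual, $\nu$ has zero area and meets such a segment in a set of zero length. The third condition is:
\begin{enumerate}
\item[(M3)] For some $r$, every segment of a leaf of $F$ whose points outside $\nu$ lie at depth at least $r$ in the spikes is a horocyclic segment.
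\end{enumerate}
Arcs of $F$ and horocyclic arcs both join points of equal depth. So it follows that every horocyclic segment meets $\nu$ in the same set as a segment of a leaf of $F$.

\begin{lemma}\label{l:glue}
Metrics of type $(t,P)$ exist. Let $m$ and $m'$ have types $(t,P)$ and $(t',P')$, with $t\le t'$. Suppose given $K$-Lipschitz maps $P^k\to P'^k$ which preserve the tangency points and multiply arc length on the sides by $e^{t'-t}$. Together with the identity of $\nu$, they form a $K$-Lipschitz map $m\to m'$ homotopic to the identity.
\end{lemma}

\begin{proof}
Choose a homeomorphism from the completion of $D_k$ to $P^k$ which is as prescribed by (M1) and (M2) on the sides, and which sends arcs of $F$ to horocyclic arcs outside a compact set. Triangulate $P^k$, and pull back the diagonals and the horocyclic foliations of the triangles. We obtain a complete lamination $\mu\supset\nu$ and a transverse measured foliation $G$, which differs from $e^tF$ only on a compact part of each polygon. The metric given by (T2) has type $(t,P)$, since $G$ determines the shears along the diagonals and the positions of the base points.

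Two nearby points of $\nu$ are joined in $m$ by a segment of a leaf followed by a horocyclic segment. Both have length at most a constant times the distance between the points. The length of the horocyclic segment is the sum of the lengths $be^{-r}$ of its arcs in the spikes. In $m'$ these lengths become $b'\exp(-e^{t'-t}r)\le Cbe^{-r}$. So the identity of $\nu$ is Lipschitz. Cutting any geodesic segment at its first and last points on $\nu$, we see that the glued map is Lipschitz. Its differential has norm at most $K$ almost everywhere, hence it is $K$-Lipschitz. It is homotopic to the identity because it has a $\Gamma$-equivariant lift.
\end{proof}

Taking $K=1$, we see that all metrics of type $(t,P)$ define the same point of $\T$. This point is $m_t(P)$. Lemmas \ref{l:maps}(b) and \ref{l:glue} give homeomorphisms
\begin{equation}\label{e:psi}
\psi:m_t(P)\longrightarrow m_t(P')
\end{equation}
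which preserve $N$ and its two foliations, and are isometric along the geodesic one. Their bi-Lipschitz constants are bounded, and tend to $1$ as $|P-P'|\to0$, \emph{uniformly in $t$}.

Suppose that $\lambda$ is orientable. The geodesic foliation of $N$ is then orientable. Extend its unit tangent field to a Lipschitz vector field on $\Sigma$, and pull the metric back by the time $c$ map of the flow. The effect is to move all base points by the distance $c$ along $\nu$, that is, to slide $P$. So two points of $U$ which differ by a sliding give the same surface. In all cases, we obtain
\begin{equation}\label{e:easy}
\boxed{\ \|P_j-P'_j\|\to0\ \Longrightarrow\ \dte\big(m_{t_j}(P_j),m_{t_j}(P'_j)\big)\to0\ }
\end{equation}
for any sequences $t_j\in\R$ and $P_j,P'_j\in\A$.

\subsection{Admissible paths give rays}
We single out the property of the models which will turn out to hold for every ray. A \textbf{calibration} of a ray $h_t$ consists of a non-empty geodesic lamination $\Lambda$ and of equivariant maps $f:\widetilde\Lambda\to T$ and $\phi_t:\widetilde\Lambda\to\widetilde h_t$, subject to two conditions. In them, $d_t(z,w)$ denotes the distance between $\phi_t(z)$ and $\phi_t(w)$.
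\begin{enumerate}
\item[(C1)] For each leaf $l$ of $\widetilde\Lambda$, the set $\pi(l)$ is a bi-infinite line. The maps $f$ and $\phi_t$ send $l$ homeomorphically onto this line and onto the geodesic with the same endpoints, respecting the orientations. On $l$ one has $d_t(z,w)=e^td_T(fz,fw)$.
\item[(C2)] For all $z,w\in\widetilde\Lambda$, the function $e^{-t}d_t(z,w)$ is non-increasing and tends to $d_T(fz,fw)$.
\end{enumerate}

\begin{proposition}\label{p:model}
If $P_t$ is admissible, then $m_t(P_t)$ is a ray with endpoint $\lambda$. It is calibrated by $\nu$, with $f$ the projection to the leaf space of $\widetilde F$ and $\phi_t$ the inclusion.
\end{proposition}

\begin{proof}
For $t\le t'$, Lemmas \ref{l:maps}(a) and \ref{l:glue} give an $e^{t'-t}$-Lipschitz map $m_t(P_t)\to m_{t'}(P_{t'})$ which is the identity on $\nu$. The length of $\nu$ is $e^ti(\lambda,\nu)$. So the path is a ray, and $e^{-t}d_t$ is non-increasing. Condition (C1) follows from (M1).

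Extend $f$ over each polygon, by sending the points at depth $r$ in a horoball to the same point as the points at depth $r$ of its two sides, and the rest of the polygon to the branch point. This is possible because the horoballs have disjoint interiors. By the argument of Lemma \ref{l:glue}, the extension is $e^{-t}$-Lipschitz. Hence $d_t(z,w)\ge e^td_T(fz,fw)$, and every closed curve $\gamma$ has length at least $e^ti(\lambda,\gamma)$.

Conversely, join $z$ to $w$ by a path of $F$-measure $d_T(fz,fw)$ made of finitely many segments of leaves of $\widetilde\nu$ and of $\widetilde F$. The distance between the ends of each segment of $\widetilde F$ stays bounded as $t\to\infty$, by the estimate of arcs in Lemma \ref{l:glue}. Hence $d_t(z,w)\le e^td_T(fz,fw)+O(1)$, which proves (C2). Taking $fz$ on the axis of $\gamma$ and $w=\gamma z$, we see that the endpoint is $\lambda$.
\end{proof}

This proves Theorem A(1). The continuity of $m$ follows from \eqref{e:easy} and from the case of constant paths.

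\section{Lengths along an arbitrary ray}\label{s:lengths}

Let $h_t$ be any ray with endpoint $\lambda$.

\begin{lemma}\label{l:calib}
The ray has a calibration. For a stretch ray, one can take for $\Lambda$ its support.
\end{lemma}

\begin{proof}
The projective measured laminations whose length is multiplied by $e^t$ between $h_0$ and $h_t$ form a non-empty compact set, which decreases with $t$. Let $\Lambda$ be the support of an element of the intersection of these sets.

There are equivariant $e^t$-Lipschitz maps $\phi_t:\widetilde h_0\to\widetilde h_t$ for which the pseudo-distances $e^{-t}d_t$ on $\widetilde h_0$ are non-increasing in $t$. For finitely many times, compose the optimal maps of (T1). For all times, use Tychonoff's theorem, since for each $t$ the equivariant $e^t$-Lipschitz maps form a compact set. By (T1), $\phi_t$ sends the leaves of $\widetilde\Lambda$ onto geodesics and multiplies arc length by $e^t$. For a stretch ray, use instead its support and the stretch maps.

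The limit $d_\infty$ of $e^{-t}d_t$ is continuous and $0$-hyperbolic. The associated metric space $T'$ is connected, so it is an $\R$-tree. The maps $\phi_t$ being onto, the translation length of $\gamma$ on $T'$ is
$$
\inf_z\inf_te^{-t}d_t(z,\gamma z)=\inf_te^{-t}\ell_{h_t}(\gamma)=i(\lambda,\gamma).
$$
A minimal irreducible action on an $\R$-tree is determined by its length function \cite{cm}. So the minimal subtree of $T'$ is $T$.

Let $f:\widetilde h_0\to T'$ be the quotient map. By cocompactness, it is at bounded distance from $\pi$. It sends a leaf $l$ of $\widetilde\Lambda$ isometrically onto a line. The interval $\pi(l)$ is at bounded distance from this line, hence equal to it.
\end{proof}

We fix a calibration. The lines $\pi(l)$ are called \textbf{$\Lambda$-lines}, and the endpoints of the leaves $l$ are called \textbf{$\Lambda$-ends}. The $\Lambda$-ends are dense in the circle at infinity. Distinct $\Lambda$-ends define distinct ends of $T$, since the leaves of $\widetilde\lambda$ crossed on the way to a $\Lambda$-end shrink to it.

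Every half-leaf of $\lambda$ is dense in $\lambda$. It therefore crosses $\Lambda$ arbitrarily far out, at angles bounded away from zero. Consequently, \emph{every regular point of $T$ lies on a $\Lambda$-line, and any two adjacent directions at a branch point are joined by a $\Lambda$-line.}

\subsection{Computations in the tree}
For distinct $\Lambda$-ends $\xi,\eta$, define the \textbf{excess}
$$
E(\xi,\eta)(t)=\lim_{z\to\xi,\ w\to\eta}\big(d_t(z,w)-e^td_T(fz,fw)\big),
$$
where $z$ and $w$ move along leaves of $\widetilde\Lambda$. The expression is non-negative by (C2). By (C1) and the triangle inequality, it is non-increasing once $z$ and $w$ are far enough along the leaves. So the limit exists. It does not depend on the leaves chosen, because two geodesics with a common end are asymptotic and $e^td_T\le d_t$. We record that
\begin{equation}\label{e:excess}
E(\xi,\eta)\geq0,\qquad e^{-t}E(\xi,\eta)(t)\ \text{ decreases to }0,
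\end{equation}
and that $E(\xi,\eta)=0$ for the two ends of a leaf.

\begin{lemma}\label{l:exch}
Suppose that a regular point of $T$ separates the $\Lambda$-ends $\xi,\xi'$ from the $\Lambda$-ends $\eta,\eta'$. Then
$$
E(\xi,\eta)+E(\xi',\eta')\approx E(\xi,\eta')+E(\xi',\eta).
$$
\end{lemma}

\begin{proof}
We may assume that the four ends are distinct. Recall that
\begin{equation}\label{e:cr}
2\,[\xi,\xi';\eta,\eta']_{h_t}=\lim\big(d_t(z,w)+d_t(z',w')-d_t(z,w')-d_t(z',w)\big)
\end{equation}
as the four points tend to the four ends. Consider the three products
$$
\Pi_1=|\xi-\eta||\xi'-\eta'|,\qquad \Pi_2=|\xi-\eta'||\xi'-\eta|,\qquad\Pi_3=|\xi-\xi'||\eta-\eta'|.
$$
The lines $\xi\eta$ and $\xi'\eta'$ of $T$ overlap in a segment of length $s>0$. By \eqref{e:cr} and \eqref{e:excess}, $\log(\Pi_3/\Pi_1)=-se^t+o(e^t)$. Ptolemy's inequality $|\Pi_1-\Pi_2|\le\Pi_3$ then gives $\log(\Pi_1/\Pi_2)\approx0$. In the expression \eqref{e:cr} for $2\log(\Pi_1/\Pi_2)$, the distances in $T$ cancel. What remains is the difference of the two sides of the statement.
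\end{proof}

Let $p,q$ be distinct regular points. Choose $\Lambda$-lines through $p$ and through $q$, oriented like $[p,q]$. Let $\xi$ be the backward end of the first and $\eta$ the forward end of the second, and put $E[p,q]=E(\xi,\eta)$.

Up to $\approx$, this function does not depend on the choices. Indeed, let $\xi\zeta$ and $\xi'\zeta'$ be two $\Lambda$-lines through $p$. The lemma gives $E(\xi,\zeta')+E(\xi',\zeta)\approx0$. Both terms being non-negative, $E(\xi,\zeta')\approx0$. The lemma applied to $\xi,\xi',\eta,\zeta'$ now gives $E(\xi,\eta)\approx E(\xi',\eta)$. The same argument applies at $q$.

In particular, $E[p,q]\approx0$ if $[p,q]$ lies in a $\Lambda$-line. Applying the lemma with a $\Lambda$-line through a regular point $r\in(p,q)$, we also get
\begin{equation}\label{e:add}
E[p,q]\approx E[p,r]+E[r,q].
\end{equation}

Consider now a branch point. For each direction $i$ at this point, choose a $\Lambda$-line through the point which uses this direction, and let $\xi_i$ be its end on that side. We make these choices equivariantly, and put
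$$
E_{ij}=E(\xi_i,\xi_j).
$$
These functions have a geometric meaning. In $\widetilde h_t$, take the horocycle centred at $\xi_i$ which meets the chosen leaf at the point lying over the branch point. Then \emph{$E_{ij}(t)$ is exactly the signed distance between the horoballs $i$ and $j$}. For a model ray, we choose for the $\xi_i$ the vertices of the corresponding polygon of $\widetilde\nu$, and we get
\begin{equation}\label{e:modelE}
E_a(t)=y_a(P_t).
\end{equation}

If $p$ and $q$ are close to the branch point, in the directions $i$ and $j$, they lie on the chosen lines. So $E[p,q]\approx E_{ij}$. It follows that
\begin{equation}\label{e:zero}
E_{ij}\approx0\quad\text{whenever a $\Lambda$-line joins the directions $i$ and $j$.}
\end{equation}
This is always the case when $i$ and $j$ are adjacent.

We claim that, for all regular points $p$ and $q$,
\begin{equation}\label{e:sum}
\boxed{\ E[p,q]\approx\sum_an_a[p,q]\,E_a.\ }
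\end{equation}
A point of $[p,q]$ at which no diagonal is followed has a neighbourhood in $[p,q]$ which lies in a $\Lambda$-line and follows no diagonal. The formula holds for the subsegments of this neighbourhood. We have just seen that it holds near the finitely many other points. Compactness and \eqref{e:add} prove the claim.

\subsection{Asymptotic estimate of cross-ratios and lengths}
For regular points $p,q$, put
$$
L_t[p,q]=e^td_T(p,q)+\sum_an_a[p,q]\,E_a(t).
$$
This quantity is $\Gamma$-invariant, and additive under subdivision at regular points.

\begin{proposition}\label{p:cr}
Let $q_1,\dots,q_4$ be regular leaves cutting off disjoint intervals $I_1,\dots,I_4$ of the circle, in cyclic order. For any points $\xi_k$ in the interior of $I_k$,
$$
2\,[\xi_1,\xi_2;\xi_3,\xi_4]_{h_t}\approx L_t[q_1,q_3]+L_t[q_2,q_4]-L_t[q_1,q_4]-L_t[q_2,q_3].
$$
For every closed geodesic $\gamma$,
$$
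\boxed{\ \ell_{h_t}(\gamma)\approx e^t\,i(\lambda,\gamma)+\sum_an_a(\gamma)\,E_a(t).\ }
$$
\end{proposition}

\begin{proof}
Suppose first that the $\xi_k$ are $\Lambda$-ends. By additivity, the right-hand side does not change when $q_k$ moves towards $\xi_k$. We may thus assume that $q_k$ lies on a $\Lambda$-line ending at $\xi_k$. The first formula then follows from \eqref{e:cr} and \eqref{e:sum}.

The cross-ratio is monotone in each $\xi_k\in I_k$, and $\Lambda$-ends are dense. For arbitrary $\xi_k$, it therefore lies, for all $t$, between the cross-ratios of two fixed quadruples of $\Lambda$-ends in the same intervals. The first formula follows.

Let $\gamma^{\pm}$ be the fixed points of $\gamma$, and let $\xi\neq\gamma^\pm$ be a fixed point of another element. Then $\ell_{h_t}(\gamma)=[\gamma^+,\gamma^-;\xi,\gamma\xi]_{h_t}$. Take $q_1$ and $q_2$ far out on the axis of $\gamma$ in $T$, and $q_4=\gamma q_3$. The right-hand side of the first formula becomes $L_t[\gamma^{-1}q_1,q_1]+L_t[\gamma^{-1}q_2,q_2]$. Both segments are fundamental domains of the axis, which gives the second formula.
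\end{proof}

\section{Convergence of a ray to a model ray}\label{s:conv}

The functions $E_{ij}$ describe necklaces only approximately. We first correct them.

\begin{lemma}\label{l:path}
There is an admissible path $P_t$ such that $y_a(P_t)\approx E_a(t)$ for every diagonal $a$.
\end{lemma}

\begin{proof}
By \eqref{e:excess}, \eqref{e:zero} and Lemma \ref{l:alg}(a), the $E_{ij}(t)$ are bounded for large $t$. Let $Z_t\in\R^D$ have coordinates $E_a(t)$, for $a$ in our fixed triangulation. Since $E_{i,i+1}\approx0$, we have $|y_a(Z_t)-E_a(t)|\le\varepsilon(t)$ for \emph{all} diagonals, with $\varepsilon(t)=Ce^{-\delta e^t}$. In particular, $Z_t$ approaches $\A$. By \eqref{e:excess}, for $0\le s\le1$,
$$
y_a(Z_{t+s})-y_a(Z_t)\le s\,y_a(Z_t)+O\big(s^2+\varepsilon(t)\big).
$$
Lemma \ref{l:alg}(b) gives $|Z_{t+s}-Z_t|=O(s+\varepsilon(t))$.

For each large integer $j$, divide $[j,j+1]$ into equal steps of length comparable to $\sqrt{\varepsilon(j)}$, and interpolate linearly between the values of $Z$ at the division points. By the two estimates above, the resulting path $Q_t$ has bounded velocity, $|Q_t-Z_t|\approx0$, and
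$$
dy_a(\dot Q_t)\le y_a(Q_t)+O\big(\theta(t)^2\big),
$$
where $\theta(t)=e^{-\delta'e^t}$ for some $\delta'>0$. With $V$ as in Lemma \ref{l:alg}(c), define
$$
P_t=Q_t-\int_t^\infty\theta(s)\big(V(Q_s)-\dot Q_s\big)\,ds.
$$
Then $|P_t-Q_t|=O(e^{-t}\theta(t))$ and $\dot P_t=(1-\theta)\dot Q_t+\theta\,V(Q_t)$. Hence, away from the division points,
$$
\frac{d}{dt}\,y_a(P_t)-y_a(P_t)\le-\kappa\,\theta+O\big(\theta^2+e^{-t}\theta\big),
$$
which is negative for $t$ at least some $t_0$. Thus $e^{-t}y_a(P_t)$ is decreasing on $[t_0,\infty)$. It tends to zero, so it is non-negative, and $P_t\in\A$. Finally, put $P_t=P_{t_0}$ for $t\le t_0$.
\end{proof}

Proposition \ref{p:cr} controls one curve at a time. The next result makes the control uniform over all curves.

\begin{proposition}\label{p:close}
Let $h_t$ and $h'_t$ be calibrated rays with endpoint $\lambda$, such that $E_a\approx E'_a$ for every diagonal $a$. Then $\dte(h_t,h'_t)\approx0$.
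\end{proposition}

\begin{proof}
\emph{Step 1: an additive estimate.} Fix a complete lamination with finitely many leaves, and let $\sigma$ be the coordinates of (S). By Proposition \ref{p:cr}, $\sigma(h_t)\approx\sigma(h'_t)$, and $e^{-t}\sigma(h_t)$ converges to a vector $\sigma_\infty$. This vector lies in the open cone, because each closed leaf has positive intersection number with $\lambda$.

Let $B$ be a closed ball centred at $\sigma_\infty$ and contained in the cone. By compactness, the length of any closed curve $\gamma$ is at most $C\ell_{h_0}(\gamma)$ on $B$, with $C$ independent of $\gamma$. By (T2), it is at most $Ce^t\ell_{h_0}(\gamma)$ on $e^tB$. Being positive and convex, it is $C'\ell_{h_0}(\gamma)$-Lipschitz on the concentric ball of half the radius. Hence, for large $t$,
\begin{equation}\label{e:additive}
|\ell_{h_t}(\gamma)-\ell_{h'_t}(\gamma)|\le Ce^{-\delta e^t}\,\ell_{h_0}(\gamma),
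\end{equation}
with $C$ and $\delta$ independent of $\gamma$.

\emph{Step 2: the systole.} Let $s_t=\min(1,\sys h_t)$. We claim that $\log(1/s_t)=o(e^t)$. Otherwise there are times $t_j\to\infty$ and simple curves $\alpha_j$ of length at most $\exp(-ce^{t_j})$ on $h_{t_j}$. Let $\beta$ be a finite filling system of curves. Its length on $h_t$ is $O(e^t)$, so $i(\alpha_j,\beta)$ is bounded, by the collar lemma. The $\alpha_j$ thus belong to a finite set. This is absurd, since $\ell_{h_t}(\alpha)\geq e^ti(\lambda,\alpha)\to\infty$ for every $\alpha$.

Cut $\gamma$ and $\beta$ into geodesic arcs shorter than $s_t/2$. Two such arcs cross at most once. For simple $\gamma$ we get
$$
\ell_{h_0}(\gamma)\le C\,i(\gamma,\beta)\le C'e^ts_t^{-2}\,\ell_{h_t}(\gamma).
$$
Together with \eqref{e:additive}, this gives $d(h_t,h'_t)\approx0$.

\emph{Step 3: the Teichm\"uller distance.} Put $K=e^{d(h_t,h'_t)}$. Consider the harmonic diffeomorphism from $h_t$ to $h'_t$, with holomorphic and antiholomorphic energy densities $\mathcal H$ and $\mathcal L$ (see \cite{wolf}). One has $\mathcal H\ge1$ and $\int(\mathcal H-\mathcal L)=2\pi|\chi(\Sigma)|$. The Hopf differential has pointwise norm $\sqrt{\mathcal H\mathcal L}$, and the Beltrami coefficient has modulus $\sqrt{\mathcal L/\mathcal H}\le\sqrt{\mathcal H\mathcal L}$.

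Comparing energies with a $K$-Lipschitz map, we get $\int(\mathcal H+\mathcal L)\le2\pi|\chi(\Sigma)|K^2$. So $\int\mathcal L=O(K-1)$ and $\int\sqrt{\mathcal H\mathcal L}=O(\sqrt{K-1})$. The Hopf differential is holomorphic, so the mean value inequality on embedded discs gives
$$
\sup\sqrt{\mathcal H\mathcal L}\le Cs_t^{-2}\sqrt{K-1}\approx0.
$$
The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem A(2)]
Calibrate $h_t$, and let $P_t$ be given by Lemma \ref{l:path}. By Proposition \ref{p:model} and \eqref{e:modelE}, Proposition \ref{p:close} applies to $h_t$ and $m_t(P_t)$. The expansion of lengths is given by Proposition \ref{p:cr}.
\end{proof}

\section{The problem of asymptotic rays}\label{s:problem}

It remains to prove the converse of \eqref{e:easy}. Some care is needed, because the surfaces can degenerate.

\begin{proposition}\label{p:conv}
Let $P_j,P'_j\in\A$ and $t_j\in\R$, and put $m_j=m_{t_j}(P_j)$, $m'_j=m_{t_j}(P'_j)$. Suppose that $d(m_j,m'_j)$ and $d(m'_j,m_j)$ tend to zero. Then $\|P_j-P'_j\|\to0$ in each of the following cases:
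\begin{enumerate}
\item[(i)] all the $p_k$ are odd;
\item[(ii)] the systole of $m_j$ is bounded below;
\item[(iii)] $\dte(m_j,m'_j)\to0$;
\item[(iv)] $P_j=P$, $P'_j=P'$, $t_j\to\infty$, and the rays $m_t(P)$ and $m_t(P')$ are asymptotic.
\end{enumerate}
\end{proposition}

We pass to subsequences freely. We may assume that $P_j\to P$ and $P'_j\to P'$, and we must show that $\|P-P'\|=0$.

\subsection{The local picture}
Let $\psi_j:\widetilde m_j\to\widetilde m'_j$ be the lift of \eqref{e:psi}, and let $\Phi_j$ be the Douady--Earle extension of its boundary values. Recall from \cite{de} that this extension is a homeomorphism, is conformally natural, and depends continuously on the boundary values. The map $\chi_j=\Phi_j^{-1}\circ\psi_j$ commutes with $\Gamma$. So $u_j(z)=\exp_z^{-1}\chi_j(z)$ is a continuous vector field on $m_j$.

Let $z_j$ be points of the foliated parts $N_j\subset m_j$. Identify the universal covers with the disc, so that a lift of $z_j$ and its image under $\psi_j$ are at the origin. A subsequence of the $\psi_j$ converges uniformly on the closed disc to a map $\psi$ which is bi-Lipschitz on $\HH$. We call $(z_j)$ \textbf{rigid} if the boundary values of every such limit are M\"obius.

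\begin{lemma}\label{l:rigid}
The sequence $(z_j)$ is rigid if the injectivity radius at $z_j$ is bounded below. In case \textup{(iii)}, every sequence is rigid.
\end{lemma}

\begin{proof}
In case (iii), the boundary maps have quasiconformal extensions with dilatation tending to $1$, and the assertion follows.

If the injectivity radius is bounded below, the deck groups of the $m_j$ subconverge geometrically to a discrete group $\Gamma_\infty$ of finite covolume. The limit $\psi$ conjugates $\Gamma_\infty$ to a group of isometries. This conjugacy preserves translation lengths, since both Thurston distances tend to zero. It is therefore induced by an isometry. This isometry agrees with $\psi$ at the attracting fixed points of $\Gamma_\infty$, which are dense in the circle.
\end{proof}

\begin{lemma}\label{l:slide}
Let $(z_j)$ be rigid. Along a subsequence, $\chi_j$ converges to a map $\chi$, and $\widetilde N_j$ converges to a set $N_\infty$ foliated by geodesics. There is $c\geq0$ such that $\chi$ moves every point of $N_\infty$ by the distance $c$ along the geodesic of the foliation through it.
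\end{lemma}

\begin{proof}
The $\Phi_j$ converge to an isometry, so $\chi$ is $\psi$ followed by an isometry, and $\chi$ is the identity at infinity. The set $N_\infty$ consists of limits of leaves of $\widetilde\nu$ and of spikes of limits of polygons.

The map $\chi$ sends a limit leaf isometrically onto a geodesic with the same ends. So it translates this leaf along itself. On a spike, $\chi$ is the affine map of Lemma \ref{l:maps}(b) followed by an isometry, and it preserves the two bounding leaves. So it translates all the rays of the spike by the same amount.

Let $\omega$ be a limit of horocyclic segments, and let $e$ be a unit normal field along $\omega$. Write $\chi(\omega(s))=\exp(v(s)e(s))$. The function $v$ is Lipschitz. The curve $\chi(\omega)$ is also a limit of horocyclic segments, so it is orthogonal to the same geodesics. By the Gauss lemma, $v'=0$ almost everywhere.

Finally, two points of $\widetilde N_j$ at bounded distance are joined in $\widetilde N_j$ by a path of bounded length, made of boundedly many horocyclic segments and segments of the geodesic foliation. To see this, follow the geodesic between them by a staircase, and go around the boundedly many cores that it meets. Passing to the limit, we see that the displacement is constant on $N_\infty$.
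\end{proof}

Thus, within any bounded distance of a rigid sequence, $u_j$ is uniformly close on $N_j$ to vectors of norm $c$ tangent to the foliation.

The injectivity radius is bounded below on the cores, since they have bounded diameter and the polygons $D_k$ are embedded. So the lemmas apply when $z_j$ is a base point of $D_k$. They show that $P^k$ and $P'^k$ have the same underlying polygon, and that their tangency points differ by a distance $c_k$. On the two sides of a spike, these points move both towards the vertex or both away from it. Hence the horoballs are alternately shrunk and enlarged by $c_k$. If $p_k$ is odd, this forces $c_k=0$. Case (i) is proved.

\subsection{Crossing the thin part}
For a simple closed geodesic $\alpha$ of length at most $\varepsilon_0$, the \textbf{tube} of $\alpha$ is the set of points lying on a loop of length at most $\varepsilon_0$ homotopic to $\alpha$. We fix $\varepsilon_0$ so small that the $10$-neighbourhoods of the tubes are disjoint annuli contained in $N$, with injectivity radius less than $1/100$.

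The components of the complement of the tubes are bounded in number and in diameter. By Lemmas \ref{l:rigid} and \ref{l:slide}, on the part of $N_j$ in each component, $u_j$ is close to a tangent field of constant norm.

Every tube is crossed by $\nu$, which is filling. Choose an oriented segment of a leaf which crosses the tube. The \textbf{jump} is the difference between the components of $u_j$ along this segment at its two ends.

\emph{It is enough to prove that all the jumps tend to zero.} Indeed, the constant norms then have a common value $c$. If $c=0$, then $P=P'$. If $c>0$, the field $u_j$ orients the geodesic foliation outside the tubes for large $j$, and this orientation extends across the tubes. Then $\nu$ and $\lambda$ are orientable, and $P'$ is obtained from $P$ by sliding.

In case (ii), there are no tubes if $\varepsilon_0$ is small enough. Two cases remain.

\begin{proof}[Proof in case \textup{(iii)}]
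Lift the neighbourhood of a tube, orient its geodesic foliation, and let $\alpha$ also denote its deck transformation. For a horocyclic segment $\omega$ in it, let $A(\omega)$ and $B(\omega)$ be the total lengths of the arcs of $\omega$ in the spikes pointing forward and backward, respectively. Pushing $\omega$ forward by a distance $r$ multiplies $A$ by $e^{-r}$ and $B$ by $e^r$. Moreover, $A+B$ is the length of $\omega$ and, up to sign, $A-B$ is its total geodesic curvature. So $A$ and $B$ pass to $C^1$ limits.

Let $l$ be a lift of the chosen leaf, parametrised by arc length, and let $\omega(r)$ be the horocyclic segment from $l(r)$ to $\alpha l$. As in the cylinders of \cite{theret}, its length has the form
$$
A(\omega(r))+B(\omega(r))=A_je^{-r}+B_je^{r}.
$$
The map $\psi_j$ multiplies the two terms by factors $\rho_j$ and $\tau_j$ which do not depend on $r$. Write $v_j(r)$ for the component of $u_j$ along $l$ at $l(r)$. We claim that, for any points $l(r_j)$ in the tubes,
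\begin{align*}
v_j(r_j)+\log\rho_j&\to0\quad\text{if }A_je^{-r_j}\geq B_je^{r_j},\\
v_j(r_j)-\log\tau_j&\to0\quad\text{if }A_je^{-r_j}\le B_je^{r_j}.
\end{align*}
Either one of the two inequalities holds along the whole crossing segment, or both hold at some point of it. So the claim implies that the jump tends to zero.

By symmetry, it is enough to prove the first assertion. Extend $\omega(r_j)$ to a horocyclic segment $\omega_j$ running from $\alpha^{-q}l$ to $\alpha^{q+1}l$, where $q\geq0$ is the least integer for which the length is at least $1$. This length is at most $2$. Let $s$ be the signed distance along $\alpha l$ from $\alpha(l(r))$ to the end of $\omega(r)$; it does not depend on $r$. The pieces of $\omega_j$ are translates of the segments $\omega(r_j+ks)$, for $-q\le k\le q$. This range of $k$ is symmetric, so $A(\omega_j)\geq B(\omega_j)$, and thus $A(\omega_j)\ge1/2$. We also have $A(\psi_j\omega_j)=\rho_jA(\omega_j)$.

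The sequence $l(r_j)$ is rigid. Pass to a subsequence as in Lemma \ref{l:slide}, with $\omega_j\to\omega$ and $v_j(r_j)\to v$. Up to an isometry, the curves $\psi_j\omega_j$ converge to $\chi(\omega)$. So do the curves obtained by pushing $\omega_j$ by $v$. All these curves have curvature at most $1$, so the convergence is $C^1$. Therefore $(\rho_j-e^{-v})A(\omega_j)\to0$, which proves the claim.
\end{proof}

\begin{proof}[Proof in case \textup{(iv)}]
The vector field is now defined for every $t$, and we denote it by $u_t$. The numbers $c_k$ are determined by $P$ and $P'$.

A point outside the interiors of the tubes is at bounded distance from a base point. Indeed, it is the centre of an embedded disc of definite area, whereas the parts of the spikes at large depth have small area. By Lemmas \ref{l:rigid} and \ref{l:slide}, the components of $u_t$ along $\nu$ at such points approach the finite set $\{\pm c_k\}$, uniformly as $t\to\infty$. So the jumps uniformly approach a finite set containing $0$.

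Fix a curve $\alpha$ which has a tube at a large time $t$, and a leaf of $\widetilde\nu$ crossing its axis. Now let $t$ increase. The jump varies continuously, because the holonomies and the positions of the points of $\widetilde\nu$ do so, by Proposition \ref{p:model}. The length of $\alpha$ is at least $e^ti(\lambda,\alpha)$, so it eventually reaches $\varepsilon_0$. At that moment, the crossing segment is a point and the jump is zero. By continuity, the jump was close to zero all along.
\end{proof}

Proposition \ref{p:conv} is proved.

\subsection{Proofs of the theorems}

\begin{proof}[End of the proof of Theorem A]
By (2), we may replace the two rays by their models. Assertion (3) follows from \eqref{e:easy} and Proposition \ref{p:conv}(iii). The first two cases of (4) follow from (i), (ii) and \eqref{e:easy}. If both paths converge, \eqref{e:easy} allows us to replace them by constant paths, and (iv) applies.
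\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\mu$ be the support of the stretch ray, and consider a complementary polygon of $\widetilde\lambda$. The diagonals followed in it by leaves of $\widetilde\mu$ do not cross. Suppose that they leave a cell with at least four vertices. For each edge $\{i,j\}$ of this cell, some leaf of $\widetilde\mu$ crosses the sides $i$ and $j$. There is an innermost such leaf, since no $\mu$-end is an endpoint of a leaf of $\widetilde\lambda$. No leaf of $\widetilde\mu$ separates two of these innermost leaves. They therefore bound one complementary region of $\widetilde\mu$, with at least four sides. This is impossible, so the diagonals followed form a triangulation $\Delta$.

Calibrate the ray by $\mu$. By \eqref{e:zero}, $E_{ij}\approx0$ for the sides and for the diagonals of $\Delta$. Hence $E_a\approx y_a(P^\Delta)$ for all $a$, and Proposition \ref{p:close} shows that the ray is strongly asymptotic to $m_t(P^\Delta)$. Conversely, $m_t(P^\Delta)$ is itself a stretch ray, with support $\nu\cup\Delta$: the shears along $\Delta$ vanish, so stretching a metric of type $(0,P^\Delta)$ gives metrics of type $(t,P^\Delta)$. The criterion and the count now follow from Theorem A(3) and (4).

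If all the $R_k$ are triangles, $\A$ is a point, and all rays with endpoint $\lambda$ are asymptotic. Otherwise $\A$ has dimension $D\geq1$. If $\lambda$ is orientable, then $D\ge2$, because the $p_k$ are even and $\sum(p_k-2)=2|\chi(\Sigma)|\geq4$. In either case there are $P,P'\in\A$ with $\|P-P'\|>0$, and the rays $m_t(P)$ and $m_t(P')$ are not asymptotic.
\end{proof}

\begin{proof}[Proof of Theorem C]
In Section \ref{s:model}, use the flat structure for which $\varphi$ is affine. It has no horizontal or vertical saddle connection. Put $\tau=\log K$. As $\varphi$ fixes the separatrices, it carries metrics of type $(t,P)$ to metrics of type $(t+\tau,P)$. So
$$
\varphi\,m_t(P)=m_{t+\tau}(P),
$$
and the points $m_t(P)$ are displaced by $\tau$. No point is displaced by less, since $\ell_{\varphi h}(\nu)=K\ell_h(\nu)$.

Suppose that $d(h,\varphi h)=\tau$. Concatenate the images, under the powers of $\varphi$, of a geodesic from $h$ to $\varphi h$. The growth of the length of $\nu$ shows that we obtain a geodesic line $h_t$. Its endpoint is multiplied by $K$ under $\varphi$, so it is a multiple of $\lambda$. Translate the parameter so that it equals $\lambda$, and let $h=h_s$. By Theorem A(2),
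$$
\dte\big(h,m_s(P_{s+j\tau})\big)=\dte\big(h_{s+j\tau},m_{s+j\tau}(P_{s+j\tau})\big)\longrightarrow0
$$
as $j\to\infty$. The set $m_s(\A)$ is compact, so it contains $h$.

Finally, $m_t(P)$ determines $t$, through the length of $\nu$. When $\lambda$ is not orientable it also determines $P$, by Proposition \ref{p:conv} applied to constant sequences. The map $m$ is then continuous, injective and proper, hence a homeomorphism onto its image.
\end{proof}

\end{document}
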